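# Extremal multinets and a uniform bound for the monodromy of line arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hesse configuration is the only complex 4‑multinet of rank at least three, that there is no essential multinet in $\mathbb P^N$ for $N\ge4$, and that the essential multinets in $\mathbb P^3$ are exactly the monomial ones. We also prove that the Milnor fiber of $n$ non‑concurrent complex lines has first Betti number at most $n+15$. For real lines this number is $n-1$ or $n+1$.

## 1. Results

### Multinets

We regard a hyperplane as a point of $\mathbb P(V)$, where $V$ is a complex vector space of linear forms. A *weak $k$‑multinet of rank $r$* is a finite set $A\subset\mathbb P(V)$ spanning $V\cong\mathbb C^r$, with a partition into $k\ge3$ nonempty classes $A_1,\dots,A_k$ and weights $m:A\to\mathbb R_{>0}$, such that:

> If a 2‑dimensional subspace $X$ contains members of two classes, then the total weight $n_X$ of $A_j\cap X$ is independent of $j$.

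Such an $X$ is a *base flat*. We have a *net* if all weights and all $n_X$ equal 1. Multinets describe pencils of hypersurfaces with $k$ completely reducible members, and the components of the first resonance variety of an arrangement [FY].

There are many examples with $(k,r)=(3,3)$. The other known examples with $r\ge3$ are:

* the *Hesse net*, formed by the four triangles in the pencil $\langle xyz,\ x^3+y^3+z^3\rangle$;
* the rank 4 nets $Q_q$, $q\ge2$, whose classes are the factors of
$$(x_1^q-x_2^q)(x_3^q-x_4^q),\quad (x_1^q-x_3^q)(x_2^q-x_4^q),\quad (x_1^q-x_4^q)(x_2^q-x_3^q).$$

Pereira and Yuzvinsky [PY] proved that $r\le5$, and that $r\le3$ if $k\ge4$. Stipins [St] and Yuzvinsky [Yu2] proved that $k\le4$ if $r\ge3$. Three questions remained.

1. Is the Hesse net the only example with $k=4$? This is known as Yuzvinsky's conjecture; see [Yu1, Yu2]. Nets with classes of size 4, 5 or 6 were excluded in [DMWZ].
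2. Is there an example of rank 5? See [PY, §6].
3. Are the $Q_q$ the only examples of rank 4? See [BY, §3.1].

**Theorem A.** *A weak $k$‑multinet of rank $r$ satisfies*
$$(k-2)(r-2)\le2 .$$
*If equality holds, all weights are equal, and $A$ is linearly equivalent to the Hesse net or to some $Q_q$.*

**Corollary.** *Suppose a pencil of hypersurfaces without fixed component has $k\ge3$ completely reducible members, whose linear factors span a space of dimension $r\ge3$. Then either $(k,r)=(3,3)$, or in suitable coordinates the pencil is the Hesse pencil or the pencil of some $Q_q$.*

For nets, a positive answer to Question 1 was announced in the preprint [BK]. It rests on equating two signature formulas, Theorems 4 and 9 there. For the Fermat 3‑net of degree $d\ge3$, these formulas give the different leading coefficients $-3$ and $-2-(d-1)(d-2)$. We therefore do not regard that argument as complete. Our proof is independent of it and allows arbitrary weights.

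### Milnor fibers

Let $f$ be the product of the equations of $n$ distinct lines in $\mathbb P^2_{\mathbb C}$, not all concurrent. The monodromy group $\mu_n$ acts on the Milnor fiber $\mathcal F=\{f=1\}\subset\mathbb C^3$. Let $e_s$ be the multiplicity of a primitive $s$‑th root of unity as a monodromy eigenvalue on $H^1(\mathcal F,\mathbb C)$. One has $e_1=n-1$.

Xie, Yu and Zheng [XYZ] recently proved that $e_s=0$ for $s\ge6$, and that $e_5=0$ for real arrangements. For the remaining $e_s$, the general upper bounds depend on the arrangement [CDO, PS]. Absolute bounds were known under extra hypotheses. Papadima and Suciu [PS] proved $e_3\le2$ when no point has multiplicity $6,9,12,\dots$. Yoshinaga [Yo] proved $e_s\le1$ for $s>1$ when the arrangement is real and has a sharp pair. To our knowledge, no unconditional bound independent of $n$ was known.

**Theorem B.** *For every such arrangement,*
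$$e_2\in\{0,2\},\qquad e_3\le4,\qquad e_4\le7,\qquad e_5\le3,$$
*and at most one of $e_2+e_4$, $e_3$, $e_5$ is nonzero. Hence $b_1(\mathcal F)\le n+15$.*

**Theorem C.** *If the lines are real, then $e_2=0$ and $e_3+e_4\le1$. Hence $b_1(\mathcal F)\in\{n-1,n+1\}$.*

We do not claim that the constants 4, 7 and 3 are sharp. We do not decide whether $e_5$ can be nonzero, or whether $e_4$ can be nonzero for real lines.

### Method

Hochstättler and Welker [HW], following Denham and Hanlon, compute the determinant of Varchenko's bilinear form one hyperplane at a time. The factor belonging to a hyperplane is block triangular. Its diagonal blocks are indexed by faces in that hyperplane, and each depends only on the localization there.

We also split a global form along one hyperplane into local forms, here for *positive Hermitian* forms. In place of determinants we compare traces of squares, using that the local forms have small rank. The two splittings are equation (1) and Lemma 4(i). They resemble the decomposition of [HW], but use none of its theorems.

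Balanced metrics and traces of squares were used by de Borbon and Panov [BP] to prove Hirzebruch‑type inequalities. For Theorem A, the new step is to keep only pairs from different classes. The class of $i\alpha\wedge\bar\alpha$ was used in [XYZ] for a single 1‑form $\alpha$. For Theorem B, the new step is to average its square over a whole eigenspace.

## 2. Balanced metrics

Given a Hermitian inner product, $P_v$ and $P_X$ denote the orthogonal projections onto a line $v$ and a subspace $X$. A positive semidefinite operator $T$ of rank at most $\rho$ satisfies
$$(\operatorname{tr}T)^2/\rho\le\operatorname{tr}T^2\le(\operatorname{tr}T)^2 .$$
For $T\ne0$, equality on the left means that $T$ is a multiple of a projection of rank $\rho$. Equality on the right means that $T$ has rank one.

Let $A\subset\mathbb P(V)$ be a finite weighted set of total weight $M$, and let $r=\dim V$. Write $m(W)$ for the weight contained in a subspace $W$. Call $A$ *stable* if $m(W)<M\dim W/r$ whenever $0\neq W\ne V$. The following lemma is standard (Kempf–Ness, Barthe, Forster; see [BP]).

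**Lemma 1.** *If $A$ is stable, some Hermitian inner product on $V$ satisfies $\sum_v m(v)P_v=(M/r)I$.*

*Proof.* Fix an inner product and unit representatives. Consider $\Phi(T)=\sum m(v)\log\langle Tv,v\rangle$ on positive definite operators of determinant 1.

Take a sequence of such operators leaving every compact set, with eigenvalues $e^{s_1}\le\dots\le e^{s_r}$. Pass to a subsequence whose orthonormal eigenbases converge. Let $W_i$ be spanned by the first $i$ limit vectors. For $v\in W_i\setminus W_{i-1}$ we have $\log\langle Tv,v\rangle\ge s_i-O(1)$. Since $\sum s_i=0$, summation by parts gives
$$\Phi(T)\ge\sum_{i<r}(s_{i+1}-s_i)\bigl(iM/r-m(W_i)\bigr)-O(1)\longrightarrow\infty .$$
So $\Phi$ attains a minimum. In the minimizing inner product, the first variation says that $\sum m(v)P_v$ is orthogonal to all traceless Hermitian operators. ∎

## 3. Proof of Theorem A

### 3.1. Stability

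Fix $v\in A_i$. The base flats through $v$ partition $A\setminus A_i$. So every class $A_j$ with $j\ne i$ has weight $\sum_{X\ni v}n_X$. As $k\ge3$, all classes have the same weight $d$.

Call a subspace $W$ *mixed* if it contains members of two classes. By the same argument, all the sets $A_j\cap W$ then have the same weight $d_W$.

**Lemma 2.** *If $W$ is mixed, $v\in A\setminus W$ and $W'=W+v$, then $d_{W'}\ge(k-1)d_W$.*

*Proof.* Let $v\in A_i$. Each $u\in(A\cap W)\setminus A_i$ spans with $v$ a base flat $X\subset W'$, and $m(u)\le n_X$. Different $u$ give different $X$, since $v\notin W$. Summing gives $(k-1)d_W\le\sum_{v\in X\subset W'}n_X=d_{W'}$. ∎

**Lemma 3.** *Every weak multinet is stable.*

*Proof.* By Lemma 2, a mixed subspace $W$ of codimension $c$ has $d_W\le2^{-c}d$. Now let $W$ be any subspace of dimension $w\ge1$ and codimension $c\ge1$ that meets $A$. Note that $2^{-c}\le w/(w+c)$, with strict inequality if $w\ge2$.

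If $W$ is mixed, then $w\ge2$ and $m(W)/(kd)\le2^{-c}<w/r$. Otherwise, adjoining a member of another class gives a mixed subspace of codimension $c-1$. Then $m(W)/(kd)\le2^{1-c}/k<w/r$. ∎

### 3.2. The inequality

Choose the inner product of Lemma 1 and put
$$M_j=\sum_{v\in A_j}m(v)P_v,\qquad M_{j,X}=\sum_{v\in A_j\cap X}m(v)P_v .$$
Along any hyperplane $v\in A_i$ with $i\ne j$, the operator $M_j$ splits over the base flats:
$$M_j=\sum_{X\ni v}M_{j,X}. \tag{1}$$
Multiply (1) by $m(v)P_v$, or by $m(v)$, take traces, and sum over $v\in A_i$. This gives
$$\operatorname{tr}(M_iM_j)=\sum_X\operatorname{tr}(M_{i,X}M_{j,X}),\qquad d^2=\sum_Xn_X^2. \tag{2}$$

Since $\sum_jM_j=(kd/r)I$ and $\operatorname{tr}M_j=d$, the sum over ordered pairs satisfies
$$\sum_{i\ne j}\operatorname{tr}(M_iM_j)=\frac{k^2d^2}{r}-\sum_j\operatorname{tr}M_j^2\le\frac{k(k-1)}{r}\,d^2. \tag{3}$$
On the other hand, $\sum_jM_{j,X}$ has rank 2 and trace $kn_X$, so
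$$\sum_{i\ne j}\operatorname{tr}(M_{i,X}M_{j,X})=\operatorname{tr}\Bigl(\sum_jM_{j,X}\Bigr)^2-\sum_j\operatorname{tr}M_{j,X}^2\ge\Bigl(\frac{k^2}{2}-k\Bigr)n_X^2. \tag{4}$$
Together, (2)–(4) give $(k-2)/2\le(k-1)/r$. This is $(k-2)(r-2)\le2$.

Suppose equality holds, so that $(k,r)$ is $(4,3)$ or $(3,4)$. Then (3) and every instance of (4) are equalities. In particular each $M_{j,X}$ has rank one. So $X$ contains exactly one member of each class, and that member has weight $n_X$. Any two members of different classes therefore have equal weight, and all weights are equal.

Normalize the weights to 1. Then $A$ is a net with $|A_j|=d$, and the other equality conditions read
$$\sum_{v\in A_j}P_v=\frac dr\,I\quad\text{for every }j, \tag{5}$$
$$\sum_{v\in A\cap X}P_v=\frac k2\,P_X\quad\text{for every base flat }X. \tag{6}$$

### 3.3. The case $(k,r)=(4,3)$

Let $F_j$ be the product of the forms in $A_j$. We first recall why the $F_j$ lie in a pencil. On a line of class $j\ge3$, the forms $F_1,F_2$ have the same $d$ simple zeros. So this line lies in a member of $\langle F_1,F_2\rangle$. Two lines of class $j$ meet outside the base locus, so they lie in the same member. Hence $F_j=a_jF_1+b_jF_2$ for all $j$, with constants $a_j,b_j$.

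Let $p$ be a vector representing a base point, and $X$ the corresponding base flat. The forms $u_j=dF_j(p)$ represent the four members of $A\cap X$, and $u_j=a_ju_1+b_ju_2$. Put $g_{ij}=\operatorname{tr}(P_{u_i}P_{u_j})$. Then
$$1-g_{ij}=\frac{|a_ib_j-a_jb_i|^2\,\|u_1\wedge u_2\|^2}{\|u_i\|^2\|u_j\|^2}.$$
So the ratios of the three positive numbers
$$(1-g_{12})(1-g_{34}),\qquad(1-g_{13})(1-g_{24}),\qquad(1-g_{14})(1-g_{23})$$
do not depend on $p$.

By (6), $P_{u_1}+P_{u_2}-P_X=-(P_{u_3}+P_{u_4}-P_X)$. Taking traces of squares gives $g_{12}=g_{34}$. Likewise $g_{13}=g_{24}$ and $g_{14}=g_{23}$. Multiplying (6) by $P_{u_1}$ and taking traces gives $g_{12}+g_{13}+g_{14}=1$.

Thus $1-g_{12}$, $1-g_{13}$, $1-g_{14}$ have fixed ratios and sum 2. Every $g_{ij}$ is therefore independent of $p$. By (5), its average over the $d^2$ base points is $1/3$. We conclude that
$$\operatorname{tr}(P_uP_v)=1/3\quad\text{whenever $u,v$ lie in different classes.} \tag{7}$$

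Let $U_j$ be the real span of the operators $P_v-I/3$ with $v\in A_j$. By (7), the four spaces $U_j$ are mutually orthogonal in the 8‑dimensional space of traceless Hermitian operators. By (5), $A_j$ contains a basis $v_1,v_2,v_3$ of $V$. The projections $P_{v_i}$ are linearly independent, so $\dim U_j\ge2$. Hence $\dim U_j=2$ for every $j$.

It follows that $I$ and all $P_v$ with $v\in A_j$ are real combinations of the $P_{v_i}$. The rank of such a combination is its number of nonzero coefficients. So $A_j=\{v_1,v_2,v_3\}$, and by (5) this basis is orthogonal.

Write $A_1=\{x,y,z\}$ with $x,y,z$ orthonormal. By (7), the three coordinates of any member of $A_2$ have equal modulus. After changing the phases of $x,y,z$, one member is $x+y+z$. The other two are orthogonal to it, so they are $x+\omega y+\omega^2z$ and $x+\omega^2y+\omega z$, where $\omega=e^{2\pi i/3}$.

Thus $F_1=xyz$ and $F_2=x^3+y^3+z^3-3xyz$. They span the Hesse pencil, which has exactly four singular members. So $A$ is the Hesse net.

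### 3.4. The case $(k,r)=(3,4)$

Let $u,v,w$ be the members of a base flat $X$. Multiplying (6) by $P_u$, $P_v$, $P_w$ in turn and taking traces gives
$$\operatorname{tr}(P_uP_v)=1/4\quad\text{whenever $u,v$ lie in different classes.} \tag{8}$$
In a suitable orthonormal basis of $X$ we have $u=(1,0)$ and $v=(1,\sqrt3)$ up to scalars. Then (6) gives $w=(-1,\sqrt3)$. So $w=s_uv$, where $s_u=I-2P_u$.

Hence, for $u\in A_i$, the reflection $s_u$ interchanges the other two classes. It also preserves $A_i$. Indeed, each member of $A_i$ is $s_vw$ with $v,w$ in the other two classes, and $s_u(s_vw)=s_{s_uv}(s_uw)$.

**Case 1: the members of $A_1$ are pairwise orthogonal.** By (5), they are the axes of an orthonormal basis, and $d=4$. By (8), after changing phases, $(1,1,1,1)\in A_2$. The coordinate reflections produce the eight points $(1,\pm1,\pm1,\pm1)$. These exhaust $A_2\cup A_3$, and the class of each is given by the parity of its signs. So there is only one such net up to linear equivalence. Since $Q_2$ with the standard inner product is one, $A\cong Q_2$.

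**Case 2: some distinct $u,u'\in A_1$ are not orthogonal.** Choose representatives with $\langle u,u'\rangle$ real, and let $\Pi$ be their complex span. There is an orthonormal basis $x_1,x_2$ of $\Pi$ in which their real span is $\{cx_1+\bar cx_2: c\in\mathbb C\}$. The three distinct members $u,u',s_uu'$ of $A_1$ then have the form $x_1+\zeta x_2$ with $|\zeta|=1$.

Represent a member of $A_2\cup A_3$ by a vector $c_1x_1+c_2x_2+y$ of norm $\sqrt2$, with $y\perp\Pi$. By (8),
$$|c_1|^2+|c_2|^2+2\operatorname{Re}(c_1\bar c_2\zeta)=1$$
for three distinct $\zeta$ on the unit circle. A line meets a circle at most twice, so $c_1c_2=0$. The member is therefore $x_1+y$ (type 1) or $x_2+y$ (type 2), with $\|y\|=1$.

By (5), both $A_2$ and $A_3$ contain both types. If $v\in A_2$ and $w\in A_3$ have different types, (8) shows that their components in $\Pi^\perp$ are proportional. So there are unit vectors $x_3,x_4\in\Pi^\perp$ with
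$$A_2\subset\{x_1-\zeta x_3,\ x_2-\zeta x_4:|\zeta|=1\},\qquad A_3\subset\{x_2-\zeta x_3,\ x_1-\zeta x_4:|\zeta|=1\}.$$
Compressing (5) for $A_2$ to $\Pi^\perp$ shows that a positive combination of $P_{x_3}$ and $P_{x_4}$ is scalar there. Hence $x_3\perp x_4$. Every member of $A_1$ is $s_vw$ with $v\in A_2$ and $w\in A_3$. So it has the form $x_1-\zeta x_2$ or $x_3-\zeta x_4$.

Put $Z_{ij}=\{\zeta:x_i-\zeta x_j\in A\}$. Then $Z_{ji}=Z_{ij}^{-1}$, and closure under reflections gives $Z_{ij}Z_{jl}\subset Z_{il}$ for distinct $i,j,l$. In particular, all these sets are nonempty.

Change phases so that $1\in Z_{1j}$ for $j=2,3,4$. Then 1 lies in every $Z_{ij}$, so all the $Z_{ij}$ coincide and are closed under multiplication. Being finite, they equal some $\mu_q$. Thus $A=Q_q$, and $q\ge2$ because the rank is 4. This proves Theorem A. ∎

### 3.5. Proof of the Corollary

Let $F_1,\dots,F_k$ be the completely reducible members. They are pairwise coprime. Weight their linear factors by multiplicity.

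Let $X$ be spanned by factors of two different members, and let $p$ be a general common zero of $X$. Every $F_j$ vanishes at $p$. Its lowest Taylor term there is a nonzero multiple of $\prod_{v\in A_j\cap X}v^{m(v)}$. If $F_i$ had smaller order than $F_j$, a third member would have a lowest term proportional to that of $F_i$, contradicting coprimality. So the factors form a weak multinet, as in [FY].

If $(k,r)\neq(3,3)$, Theorem A gives $F_j=G_j^{\,m}$, where the $G_j$ are the completely reducible members defining the Hesse net or $Q_q$. For $m\ge2$, the $m$‑th powers of three distinct members of a pencil are linearly independent. Hence $m=1$. ∎

## 4. Proof of Theorem B

### 4.1. Splitting the Hodge form along a line

Let $m_p$ be the number of lines through an intersection point $p$. Let $\Sigma$ be the blow‑up of $\mathbb P^2$ at the points with $m_p\ge3$, with line class $H$ and exceptional curves $E_p$.

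The Milnor fiber is a $\mu_n$‑cover of the complement of the lines. Let $\widehat Y$ be the normalization of $\Sigma$ in this cover, $Y$ its minimal resolution, and $\pi:Y\to\Sigma$ the induced map. We use the following standard facts; see [XYZ, §2 and Lemma 3.1].

* $\widehat Y$ has only cyclic quotient singularities, and $\mu_n$ acts on $Y$.
* Exactly one curve $C_p\subset Y$ maps onto $E_p$. It is the cyclic cover $y^{\delta}=\prod_{i=1}^{m_p}(t-t_i)$, where $\delta=\gcd(n,m_p)$ and the $t_i$ are the directions of the lines through $p$. The group $\mu_n$ acts on it through $\mu_\delta$. All other components of $Y\setminus\mathcal F$ are rational.
* The injective map $H^1(Y,\mathbb C)\to H^1(\mathcal F,\mathbb C)$ is onto every eigenspace with eigenvalue different from 1.

For $a\in(0,1)\cap\frac1n\mathbb Z$, consider the holomorphic 1‑forms on $Y$ which, as multivalued forms on the complement, are multiplied by $e^{2\pi ia}$ around each line. Call this space $V_a$, and put $h_a=\dim V_a$. By Hodge decomposition,
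$$e_s=h_a+h_{1-a}\quad\text{if $a$ has denominator }s. \tag{9}$$
If $s\nmid n$, then $e_s=0$.

**Lemma 4.** *There are Hermitian forms $B>0$ and $B_p\ge0$ on $V_a$, indexed by the points with $m_p\ge3$, such that:*

(i) *$B=\sum_{p\in\ell}B_p$ for every line $\ell$ of the arrangement;*

(ii) *$B(\alpha,\alpha)^2=\sum_pB_p(\alpha,\alpha)^2$ for all $\alpha\in V_a$;*

(iii) *if $B_p\ne0$, then $am_p\in\mathbb Z$ and $\operatorname{rank}B_p\le(1-a)m_p-1$.*

*Proof.* For $\alpha,\beta\in V_a$, the class of $i\alpha\wedge\bar\beta$ is $\mu_n$‑invariant. Holomorphic 1‑forms vanish on rational curves, so this class is orthogonal to the exceptional curves of $Y\to\widehat Y$. It therefore comes from $H^2(\widehat Y,\mathbb C)^{\mu_n}=H^2(\Sigma,\mathbb C)$. Write it as $\pi^*D(\alpha,\beta)$, where
$$D(\alpha,\beta)=B(\alpha,\beta)H-\sum_pB_p(\alpha,\beta)E_p .$$

Then $nB$ and $nB_p$ are the integrals of $i\alpha\wedge\bar\beta$ over the pullbacks of a general line and of $E_p$. So both are semidefinite. If $B(\alpha,\alpha)=0$, then $\alpha$ vanishes along the preimage of every general line, and hence $\alpha=0$.

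The strict transform of $\ell$ has class $H-\sum_{p\in\ell}E_p$, and its preimage consists of rational curves. This gives (i). The identity $\alpha\wedge\alpha=0$ gives $D(\alpha,\alpha)^2=0$, which is (ii).

The form $B_p$ depends only on restrictions to $C_p$. The $m_p$‑th power of the monodromy fixes $C_p$ pointwise, so these restrictions vanish unless $am_p\in\mathbb Z$. In that case, taking all $t_i$ finite,
$$\alpha|_{C_p}=R(t)\prod_i(t-t_i)^{a-1}\,dt$$
with $R$ a rational function. Holomorphy on $C_p$ forces $R$ to be a polynomial of degree at most $(1-a)m_p-2$. This gives (iii). ∎

Let $S_a=\{p:B_p\ne0\}$.

**Proposition 5.** *If $h=h_a>0$, then*
$$n^2\le\sum_{p\in S_a}m_p^2, \tag{10}$$
$$\frac{h}{h+1}\,n^2\le\sum_{p\in S_a}m_p\Bigl(m_p-\frac1{1-a}\Bigr). \tag{11}$$

Inequality (10) is essentially the criterion of [XYZ]. Inequality (11) is the new one. It is an equality for the Hesse arrangement with $a=1/4$ and $h=2$.

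*Proof.* Regard the $B_p$ as matrices in a $B$‑orthonormal basis. Put $w_p=\operatorname{tr}B_p$ and $\rho_p=\operatorname{rank}B_p$. For Hermitian $T$, the average of $\langle T\alpha,\alpha\rangle^2$ over the unit sphere of $\mathbb C^h$ is
$$\frac{(\operatorname{tr}T)^2+\operatorname{tr}T^2}{h(h+1)}.$$
Averaging (ii) therefore gives
$$h(h+1)=\sum_{p\in S_a}\bigl(w_p^2+\operatorname{tr}B_p^2\bigr)\ge\sum_{p\in S_a}\frac{\rho_p+1}{\rho_p}\,w_p^2 .$$
Taking traces in (i) and summing over all lines gives $nh=\sum m_pw_p$. By Cauchy–Schwarz,
$$n^2h^2\le h(h+1)\sum_{p\in S_a}\frac{\rho_p}{\rho_p+1}\,m_p^2 .$$
Now $\rho_p\le h$ gives (10), and (iii) gives (11). ∎

### 4.2. Two counting inequalities

Counting pairs of lines gives
$$\sum_pm_p(m_p-1)<n^2. \tag{12}$$
The next inequality is a weak form of the Langer–Bojanowski inequality. We check its hypothesis and then derive it as in [BP].

**Lemma 6.** *If some $h_a$ is positive, then*
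$$\sum_pm_p(m_p-2)<\tfrac23n^2. \tag{13}$$

*Proof.* There is a point of multiplicity at least 3, so $n\ge4$. We claim that $m_p<2n/3$ for every $p$.

Suppose $m_p\ge2n/3$, and put $c=n-m_p$. Then $1\le c\le m_p/2$. Choose $\alpha$ with $B(\alpha,\alpha)=1$, and put $b_q=B_q(\alpha,\alpha)$. For $q\in S_a\setminus\{p\}$, let $c_q\ge2$ be the number of lines through $q$ that miss $p$.

Summing (i) over the lines missing $p$ gives $c=\sum_{q\ne p}c_qb_q$. Summing it over the lines through $p$ gives
$$m_p(1-b_p)\le\sum_{q\ne p}b_q\le c/2 .$$
So $b_p\ge3/4$, and (ii) gives $\sum_{q\ne p}b_q^2\le7/16$. Also $\sum c_q^2\le2\sum c_q(c_q-1)\le2c(c-1)$. Cauchy–Schwarz now yields $c^2\le\frac78c(c-1)$, which is impossible. This proves the claim.

So the arrangement with unit weights is stable. In the inner product of Lemma 1,
$$\frac{n^2}{3}=\operatorname{tr}\Bigl(\sum_\ell P_\ell\Bigr)^2=n+\sum_p\Bigl[\operatorname{tr}\Bigl(\sum_{\ell\ni p}P_\ell\Bigr)^2-m_p\Bigr]\ge n+\sum_p\Bigl(\frac{m_p^2}{2}-m_p\Bigr).\qquad∎$$

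### 4.3. The bounds

Suppose $h_a>0$. For $m\ge6$ we have $m(m-2)\ge\frac23m^2$. So (10) and (13) imply:
$$S_a\text{ contains a point with }m_p\le5. \tag{14}$$
By Lemma 4(iii), $a\in\{\frac12,\frac13,\frac14,\frac15,\frac25,\frac35\}$. By (9), $e_s=0$ for $s\ge6$, and
$$e_2=2h_{1/2},\qquad e_3=h_{1/3},\qquad e_4=h_{1/4},\qquad e_5=h_{2/5}+h_{3/5}.$$

Now insert (12) and (13) into (11). In the last row we use that $m\ge5$ on $S_{2/5}$.

| $a$ | upper bound for $m-\frac1{1-a}$ | strict upper bound for $\frac h{h+1}$ | conclusion |
|---|---|---|---|
| $\frac12,\ \frac35$ | $m-2$ | $\frac23$ | $h\le1$ |
| $\frac13$ | $\frac12(m-1)+\frac12(m-2)$ | $\frac56$ | $h\le4$ |
| $\frac14$ | $\frac23(m-1)+\frac13(m-2)$ | $\frac89$ | $h\le7$ |
| $\frac25$ | $\frac{10}9(m-2)$ | $\frac{20}{27}$ | $h\le2$ |

This gives the stated bounds on $e_2,\dots,e_5$.

Next suppose $h_a,h_b>0$, where $a$ and $b$ have coprime denominators. On $S_a\cup S_b$ we have $m_p(m_p-2)\ge\frac13m_p^2$. On $S_a\cap S_b$ we have $m_p\ge6$, so $m_p(m_p-2)\ge\frac23m_p^2$. Hence, by (10),
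$$\sum_pm_p(m_p-2)\ge\frac13\sum_{S_a}m_p^2+\frac13\sum_{S_b}m_p^2\ge\frac23n^2,$$
contradicting (13). So at most one of $e_2+e_4$, $e_3$, $e_5$ is nonzero. Finally,
$$b_1(\mathcal F)-(n-1)=e_2+2e_3+2e_4+4e_5\le\max(2+14,\ 8,\ 12)=16.\qquad∎$$

## 5. Proof of Theorem C

From now on the lines are real.

### 5.1. The eigenvalue $-1$

The motion argument in the next lemma is folklore for simple arrangements. We need it in the presence of multiple points.

**Lemma 7.** *Color a non‑concurrent arrangement in $\mathbb{RP}^2$ red and blue, using both colors. Then some triangular chamber has sides of both colors.*

*Proof.* Choose an affine chart containing all intersection points, and a vector $u$ parallel to no line. At time $\tau$, translate the red lines by $\tau u$. Each two‑colored triple of lines is concurrent at exactly one time, and for some triple this time is nonzero.

Let $\tau_0$ be such a nonzero time of least absolute value. We may assume $\tau_0>0$. Among the two‑colored triples concurrent at $\tau_0$, choose one whose triangle $T$ at time 0 has least area. The triangles $T(\tau)$ are homothetic, and they shrink to a point as $\tau\to\tau_0$.

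Suppose a line $\ell$ meets the interior of $T$. If it first ceases to meet the interior at a time $\tau_1<\tau_0$, it passes through a vertex of $T(\tau_1)$. By the choice of $\tau_0$, the line $\ell$ and the two sides at that vertex have the same color. They then move rigidly together, so $\ell$ still enters the interior at time $\tau_1$. This is a contradiction.

Hence $\ell$ passes through the limit point at time $\tau_0$. At time 0, the line $\ell$ and two sides of $T$ bound a smaller triangle. These three lines are concurrent at $\tau_0$ but not at 0, so they use both colors. This contradicts the choice of $T$. So $T$ is a chamber. ∎

**Proposition 8.** *$e_2=0$.*

*Proof.* Otherwise $h_{1/2}=1$. A smooth model of the double plane $y^2=f$ then has irregularity 1. Its Albanese map is a fibration with connected fibers over an elliptic curve $E$. The deck involution and complex conjugation descend to $E$, and the deck involution acts by $-1$ on its 1‑form.

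Passing to quotients by this involution gives a real rational map
$$\varphi=[R_0:R_1]:\mathbb P^2\dashrightarrow\mathbb P^1,$$
where $R_0,R_1$ are coprime real forms and the general member of their pencil is irreducible. Let $Q$ be a real binary quartic vanishing at the four branch points $t_1,\dots,t_4$ of $E\to\mathbb P^1$. The double plane is birationally the pullback of this cover. So
$$Q(R_0,R_1)=\pm fg^2$$
for a real form $g$. The member over $t_j$ is $F_j=f_jg_j^2$, where $f=f_1f_2f_3f_4$ up to a constant.

At most one $f_j$ is constant, because a pencil spanned by two squares has reducible general member. If $f_j$ is nonconstant, then $t_j$ is the image of a real line, so it is real. Hence all four $t_j$ are real. Number them in cyclic order on $\mathbb{RP}^1$ so that $f_1$ and $f_3$ are nonconstant. Color the lines of $f_1$ red, those of $f_3$ blue, and the others grey.

On a grey line, $F_1$ and $F_3$ are nonzero and proportional, so $f_1f_3$ restricts to a constant times a square. Thus:

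> (∗) Every point of a grey line lies on an even number of lines that are red or blue.

If all red and blue lines passed through one point, (∗) would force every grey line through it too, which is excluded. So Lemma 7 gives a closed triangular chamber $T$ of the red and blue lines with sides of both colors. A grey line entering its interior would cross a side away from the vertices, contrary to (∗). Hence $f$, which has even degree, has constant sign on the interior of $T$.

It follows that, for a fixed sign $\varepsilon$, the map $\varphi$ sends $T$ minus the finitely many base points into $\{\varepsilon Q\ge0\}\subset\mathbb{RP}^1$. This set consists of two disjoint arcs, with $t_1$ in one and $t_3$ in the other. But the image is connected and contains both $t_1$ and $t_3$. This is a contradiction. ∎

### 5.2. Multiplicity one

**Lemma 9.** *Each $B_p$ is a scalar multiple of $B$, and $\alpha\wedge\beta=0$ for all $\alpha,\beta\in V_a$.*

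*Proof.* Complex conjugation extends to an involution $\sigma$ of $Y$ that inverts the action of $\mu_n$. So $\alpha\mapsto\overline{\sigma^*\alpha}$ is an antilinear involution of $V_a$. Call its fixed vectors real. They span $V_a$.

Let $\alpha,\beta$ be real. Then $\sigma^*(i\alpha\wedge\bar\beta)=-i\beta\wedge\bar\alpha$. Conjugation acts by $-1$ on $H^2(\Sigma)$, since all the blown‑up points are real. Hence $D(\alpha,\beta)=D(\beta,\alpha)$. Anticommutativity of 1‑forms now gives
$$D(\alpha,\alpha)\cdot D(\beta,\beta)=-D(\alpha,\beta)\cdot D(\beta,\alpha)=-D(\alpha,\beta)^2=0 .$$
The left side is a positive multiple of the squared $L^2$ norm of $\alpha\wedge\beta$. So $\alpha\wedge\beta=0$.

The same equation reads $B(\alpha,\alpha)B(\beta,\beta)=\sum_pB_p(\alpha,\alpha)B_p(\beta,\beta)$. By Lemma 4(ii), this is a case of equality in Cauchy–Schwarz. So $B_p(\alpha,\alpha)/B(\alpha,\alpha)$ is independent of the nonzero real vector $\alpha$. Both forms are symmetric on real vectors, so polarization finishes the proof. ∎

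Thus every nonzero $B_p$ has rank $h_a$. By (14) and Lemma 4(iii), $h_{1/3}\le1$ and $h_{1/4}\le2$.

Suppose $h_{1/4}=2$. By Lemma 9 and the Castelnuovo–de Franchis theorem, $V_{1/4}$ is pulled back along a fibration $Y\to C$ with connected fibers, where $C$ has genus at least 2. The group $\mu_n$ preserves the foliation defined by $V_{1/4}$, so it acts on $C$.

By (14), $S_{1/4}$ contains a quadruple point $p$. The curve $C_p$ has genus 3, and it maps equivariantly onto $C$ because $B_p\ne0$. There are two cases.

* If $C$ has genus 2, the monodromy acts on $H^0(C,\Omega^1)$ by a scalar $\pm i$. But an automorphism acting by a scalar preserves every fiber of the canonical map. So it is the identity or the hyperelliptic involution, and the scalar is $\pm1$.
* If $C$ has genus 3, then $C_p\cong C$ by Riemann–Hurwitz. The form $\prod_{i=1}^4(t-t_i)^{-1/2}dt$ pulls back to a nonzero element of $V_{1/2}$, contradicting Proposition 8.

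Both cases are impossible. Hence $e_3\le1$ and $e_4\le1$, and by Theorem B at most one of them is nonzero. Since $e_2=0$, and $e_s=0$ for $s\ge5$ by [XYZ], Theorem C follows. ∎
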